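\documentclass[reqno]{amsart}
\usepackage{amssymb}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\I}{\mathcal I}
\newcommand{\HH}{\mathcal H}
\newcommand{\ve}{\varepsilon}
\newcommand{\pp}{\partial}
\newcommand{\dist}{\operatorname{dist}}

\newtheorem{teo}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\numberwithin{equation}{section}

\begin{document}

\title{Nonlocal $s$-minimizing cones and Lawlor's curvature criterion}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
An open cone $E\subset\R^N$ is $s$-minimal, $0<s<1$, when
$$
H^s_E(p):=\text{p.v.}\int_{\R^N}\frac{\chi_E(x)-\chi_{E^c}(x)}{|x-p|^{N+s}}\,dx=0
$$
at the regular points of $\pp E$. We prove that such a cone minimizes the $s$-perimeter if its link is smooth, has normal radius at least $L/N$, and satisfies $|A|+|H|\le N/L$. The constant $L$ depends neither on $N$ nor on $s$. This is a nonlocal counterpart of Lawlor's curvature criterion.

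We show that every isoparametric family contains exactly one leaf spanning an $s$-minimal cone, and that in all large dimensions this cone is minimizing for every $s$. This covers the $s$-Lawson cones with connected link and the inhomogeneous families of Ferus, Karcher and M\"unzner. A version of the criterion for singular links gives algebraic cones which minimize all $s$-perimeters, and whose singular sets are not topological manifolds and have stratifications of any prescribed depth.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Fractional minimizing cones}

Let $0<s<1$. The $s$-perimeter of $E\subset\R^N$ in a bounded open set $O$, introduced by Caffarelli, Roquejoffre and Savin \cite{crs}, is
$$
\I_s(E,O)=\frac12\iint_{\R^{2N}\setminus(O^c\times O^c)}\frac{|\chi_E(x)-\chi_E(z)|}{|x-z|^{N+s}}\,dx\,dz .
$$
The set $E$ is {\em $s$-minimizing} if $\I_s(E,O)\le \I_s(G,O)$ for every such $O$ and every $G$ with $G\triangle E\subset O$. At regular boundary points a minimizer satisfies
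\begin{equation}\label{eq}
H^s_E(p):=\text{p.v.}\int_{\R^N}\frac{\chi_E(x)-\chi_{E^c}(x)}{|x-p|^{N+s}}\,dx=0,
\end{equation}
and solutions of \eqref{eq} are called {\em $s$-minimal}. Blow-ups of minimizers are minimizing cones. Thus the question of which singularities can occur is the question of which $s$-minimal cones are minimizing.

Minimizing cones are flat for $N=2$ \cite{sv} and $N=3$ \cite{r3}. They are flat for $N\le7$ when $s$ is close to $1$ \cite{cv}, and in that range stability is enough \cite{dstv}. In the other direction, D\'avila, del Pino and Wei \cite{ddw} found, for all $m,n$ and $s$, a unique $s$-minimal cone of the form $|v|=\alpha|u|$ in $\R^m\times\R^n$, the $s$-Lawson cone $C^n_m(s)$. They showed that these cones are stable for $m+n=7$ and small $s$.

Minimality of singular cones was obtained only recently. Palatucci \cite{pal} proved it for $C^3_4(s)$ and small $s$, and Gui, Qian, Wei and Zhao \cite{gqwz} reached the whole range of stability of this cone; see also \cite{gqwz2}. For the Simons cone in $\R^8$ it is due to Novaga and Paolini \cite{np} when $s$ is near $1$, and to del Pino and Wei \cite{dw} for all $s$. General radial kernels are treated in \cite{rad}. These examples are quadratic cones, and the proofs are computations adapted to each of them. As far as we know, the literature contains no singular $s$-minimizing cone other than quadratic cones and their products with Euclidean spaces.

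\subsection{A curvature criterion}

For the classical area, the examples of Bombieri, De Giorgi and Giusti \cite{bdg} and Lawson \cite{lawson} were followed by a general theorem of Lawlor \cite{lawlor}. It says that a regular minimal cone is minimizing if, in relation to the dimension, its link is not too curved and does not come too close to itself. Our first result is a theorem of this kind for the $s$-perimeter.

Let $E$ be an open cone whose link $\Gamma=\pp E\cap S^{N-1}$ is a smooth nonempty hypersurface of the sphere. We write $|A|$ for the Hilbert--Schmidt norm of the second fundamental form of $\Gamma$, and $H$ for its trace. By the {\em normal radius} we mean the largest $\tau$ such that each point of $\Gamma$ is on the boundary of two open geodesic balls of $S^{N-1}$ of radius $\tau$, one in $E$ and one in $E^c$.

\begin{teo}\label{teo1}{\bf (The curvature criterion)}
There is an absolute constant $L$ with the following property. Let $0<s<1$, and let $E\subset\R^N$ be an $s$-minimal cone with smooth link $\Gamma$. Assume that
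\begin{equation}\label{crit}
\text{the normal radius is at least }\ \frac LN,\qquad |A|+|H|\le\frac NL\quad\text{on }\Gamma .
\end{equation}
Then $E$ is $s$-minimizing. More precisely, there is $c=c(N,s)>0$ such that
$$
\I_s(G,O)\ge \I_s(E,O)+c\int_{G\triangle E}\frac{\dist(x,\pp E)}{|x|^{1+s}}\,dx
$$
whenever $O$ is bounded and open and $G\triangle E\subset O$.
\end{teo}

No symmetry is assumed, and \eqref{crit} does not involve $s$. The condition on the normal radius cannot be omitted. As $s\to1$ the two sheets of $C^1_2(s)$ collapse onto a plane \cite{ddw}, so that $|A|+|H|\to0$, but these cones are not minimizing \cite{cv}.

Lawlor constructs a retraction onto the cone which does not increase area. We use instead a sub-calibration in the sense of De Philippis and Paolini \cite{dpp}. Nonlocal calibrations are due to Cabr\'e \cite{cabre} and Pagliari \cite{pagliari}, and the proofs of minimality quoted above also use calibration arguments. Our task is to find the sign of the fractional mean curvature of the level sets of a barrier, with no formula for the cone. We write the kernel as an average of Gaussians and use estimates that do not depend on the dimension.

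\subsection{Isoparametric cones}

A hypersurface of the sphere is isoparametric if its principal curvatures are constant. Its parallel hypersurfaces form an {\em isoparametric family}. By M\"unzner \cite{munzner}, the number $g$ of distinct principal curvatures is $1,2,3,4$ or $6$. The case $g=2$ corresponds to the Lawson cones with $m,n\ge2$. For $g=4$, Ferus, Karcher and M\"unzner \cite{fkm} constructed infinitely many inhomogeneous families. The cone over the minimal leaf of a family is area minimizing in large dimensions \cite{fk,lawlor}. This persists in the whole range of $s$.

\begin{teo}\label{teo2}{\bf (Isoparametric $s$-cones)}
For each $0<s<1$, every isoparametric family in $S^{N-1}$ with $g\ge2$ has exactly one leaf whose cone is $s$-minimal. There is an absolute constant $N_0$ such that this cone is $s$-minimizing whenever $N\ge N_0$.
\end{teo}

In particular $C^n_m(s)$ is minimizing for all $s$ if $m,n\ge2$ and $m+n\ge N_0$. Also, for every $s$ there are $s$-minimizing cones whose link is smooth, connected and not homogeneous.

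\subsection{Cones with stratified singular sets}

The singular set of each of the preceding cones, or of its product with $\R^j$, is a linear subspace. The criterion has a form for singular links, Theorem \ref{teo4} below, which shows that singular sets can be more complicated.

\begin{teo}\label{teo3}{\bf (Singular sets of arbitrary depth)}
For every $k\ge1$ there are $N$ and a homogeneous polynomial $P$ of degree $2^{k+1}$ on $\R^N$ such that $E=\{P>0\}$ is $s$-minimizing for all $0<s<1$, and the singular set $S_k$ of $\pp E$ has the following structure. There are closed cones
$$
S_k\supsetneq S_{k-1}\supsetneq\dots\supsetneq S_0=\{0\}
$$
such that, for $1\le j\le k$, $S_{j-1}$ is exactly the set of points near which $S_j$ is not a topological manifold.
\end{teo}

These cones are preimages of a Simons cone under compositions of quadratic maps defined by Clifford systems. Such maps are well known as harmonic morphisms \cite{ow}, and Radeschi \cite{radeschi} used them to pull back foliations of spheres.

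The constants $L$ and $N_0$ are not computed, and they are large. Our results therefore say nothing about the existence of singular minimizers for $4\le N\le 6$ and general $s$.

\medskip
In Section \ref{scheme} we state the general criterion and reduce it to three propositions, which are proved in Sections \ref{barrier}--\ref{far}. Theorems \ref{teo2} and \ref{teo3} are proved in Sections \ref{iso} and \ref{strat}. The Appendix contains the Gaussian estimates that we use.

\section{Scheme of the proof of Theorem \ref{teo1}}\label{scheme}

Norms of matrices are always Hilbert--Schmidt norms. Let $S\subset\R^N$ be closed, let $\Omega=\R^N\setminus S$, and let $K\ge4$, $\ve>0$. We call $w\in C^\infty(\Omega)$ a {\em $(K,\ve)$-weight} if $\Delta w>0$, the function
$$
\rho=(\Delta w)^{-1/2}
$$
extends continuously by zero to $S$, and in $\Omega$
\begin{gather}
\frac1K\le\rho|\nabla w|\le\frac14,\qquad \Delta\frac1\rho\le0,\label{W1}\\
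\rho^2|D^2w|+|\nabla\rho|+\rho|D^2\rho|+\rho|\Delta\rho|\le\ve .\label{W2}
\end{gather}
Note that $\rho$ is then $\ve$-Lipschitz on $\R^N$. It plays the role of a local unit of length.

\begin{teo}\label{teo4}
For each $K$ there is $\ve=\ve(K)>0$ such that the following holds for all $N$ and all $0<s<1$. Let $w$ be a $(K,\ve)$-weight. Let $E$ be an open set such that $\Sigma=\pp E\setminus S$ is a smooth nonempty hypersurface on which $H^s_E=0$. Assume that each $p\in\Sigma$ is on the boundary of two open balls of radius $\rho(p)/\ve$, one in $E$ and one in $E^c$, and that
\begin{equation}\label{G}
|A_\Sigma|+|H_\Sigma|+|\pp_\nu w|\le\frac\ve\rho\quad\text{on }\Sigma .
\end{equation}
Then, for $O$ bounded and open and $G\triangle E\subset O$,
$$
\I_s(G,O)\ge\I_s(E,O)+c(K,N,s)\int_{G\triangle E}\min\Big(1,\frac{\dist(x,\pp E)}{\rho}\Big)\rho^{-s}\,dx ,
$$
with $c(K,N,s)>0$.
\end{teo}

Let $Z$ be a standard Gaussian vector in $\R^N$, and let $\gamma_r$ be the density of $rZ$. By scaling, $|z|^{-N-s}=a_{N,s}\int_0^\infty\gamma_r(z)r^{-1-s}dr$. Suppose that $\pp F$ is $C^2$ near $x\in\pp F$. Subtracting the tangent half-space and using Fubini's theorem, we get $H^s_F(x)=2a_{N,s}\HH_F(x)$, where
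\begin{equation}\label{gauss}
\HH_F(x)=\int_0^\infty\Big(\PP(x+rZ\in F)-\frac12\Big)\frac{dr}{r^{1+s}} .
\end{equation}

From here to the end of Section \ref{far} we work under the hypotheses of Theorem \ref{teo4}. Unless stated otherwise, $C$ and $\kappa$ are positive constants that depend only on $K$. No smallness condition on $\ve$ will depend on $N$ or $s$. We put
$$
\delta=\ve^{1/2},\qquad M=\ve^{-1/2}.
$$
Let $d$ be the signed distance to $\pp E$, positive in $E$. Fix a smooth odd function $\psi$ with $0\le\psi'\le1$, $\psi(\tau)=\tau$ for $|\tau|\le1$ and $\psi'(\tau)=0$ for $|\tau|\ge3$. Our barrier is the function $T$ defined in $\Omega$ by
$$
f=M\rho\,\psi\Big(\frac d{M\rho}\Big),\qquad T=fe^w .
$$
Thus $E\cap\Omega=\{T>0\}$. We have $f=d$ where $|d|\le M\rho$, and $M\rho\le|f|\le3M\rho$ elsewhere. We write $F_x=\{T>T(x)\}$.

\begin{prop}\label{pbar}
For small $\ve$, the function $f$ is smooth in $\Omega$, and
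\begin{gather}
\rho|D^2d|\le C\ve,\qquad \rho|\nabla d\cdot\nabla w|\le C\delta\qquad\text{where }|d|<4M\rho,\label{d}\\
|\nabla f|\le2,\qquad \rho|D^2f|+\rho|\Delta f|\le C\delta,\label{f}\\
|\nabla T|\ge\kappa e^w\Big(1+\frac{|f|}\rho\Big),\qquad \rho|D^2T|\le Ce^w\Big(1+\frac{|f|}\rho\Big).\label{T}
\end{gather}
\end{prop}

The next two results give the sign of the curvature of the level sets.

\begin{prop}\label{pnear}
Let $R_1\ge1$. If $\ve$ is small in terms of $K$ and $R_1$, then
$$
\HH_{F_x}(x)\ge\kappa\min\Big(1,\frac{d(x)}{\rho(x)}\Big)\rho(x)^{-s}\qquad\text{whenever } 0<d(x)\le R_1\rho(x).
$$
\end{prop}

\begin{prop}\label{pfar}
There is $R_1=R_1(K)\ge1$ such that, for small $\ve$,
$$
\HH_{F_x}(x)\ge\kappa\rho(x)^{-s}\qquad\text{whenever } x\in\Omega,\ d(x)>R_1\rho(x).
$$
\end{prop}

\begin{proof}[Proof of Theorem \ref{teo4}]
We shall see in Section \ref{barrier} that $S$ is a null set and that $\rho^{-1}$ is locally integrable. For $t>0$ consider the integrable kernel $J_t=a_{N,s}\int_t^\infty\gamma_r\,r^{-1-s}dr$, and let $\I^t$ be the perimeter defined with it. The level sets of $T$ are null by \eqref{T}, so
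$$
h_t(x):=\int\operatorname{sign}(T(z)-T(x))J_t(z-x)\,dz=2a_{N,s}\int_t^\infty\Big(\PP(x+rZ\in F_x)-\frac12\Big)\frac{dr}{r^{1+s}} .
$$
For every set $G$,
$$
|\chi_G(x)-\chi_G(z)|\ge(\chi_G(x)-\chi_G(z))\operatorname{sign}(T(x)-T(z)),
$$
with equality almost everywhere when $G=E$. Integrating, we find
\begin{equation}\label{cal}
\I^t(G,O)\ge\I^t(E,O)+\int(\chi_E-\chi_G)h_t .
\end{equation}

By \eqref{T}, $|D^2T|\le C|\nabla T(x)|/\rho(x)$ in the ball $B(x,\rho(x))$. Comparison with the tangent half-space gives $|\PP(x+rZ\in F_x)-\frac12|\le C(K,N)\min(1,r/\rho(x))$. Hence $|h_t|\le C(K,N,s)\rho^{-s}$. We let $t\to0$ in \eqref{cal}, using monotone convergence for the perimeters and dominated convergence for the last term. In $E$, the limit of $h_t$ is bounded below by Propositions \ref{pnear} and \ref{pfar}. Exchanging the two phases preserves the hypotheses and changes $T$ into $-T$, so the limit of $-h_t$ has the corresponding bound in $E^c$. The result follows.
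\end{proof}

\begin{proof}[Proof of Theorem \ref{teo1}]
Take $K=4$, $\ve=\ve(4)$, $S=\{0\}$ and
$$
w=\frac{N-2}{16}\log|x|,\qquad\text{so that}\qquad\rho=\frac{4|x|}{N-2},\quad\rho|\nabla w|=\frac14 .
$$
The normal radius is at most $\pi/2$, so $N\ge2L/\pi$. For large $L$ it follows that \eqref{W1} holds. So does \eqref{W2}, whose left side is $O(N^{-1/2})$.

On the cone, $\pp_\nu w=0$ and $|A_\Sigma|+|H_\Sigma|\le N/(L|x|)$. The cones over the two geodesic balls at $p/|p|$ contain Euclidean balls of radius $L|p|/N$ tangent at $p$. Thus Theorem \ref{teo4} applies if, in addition, $L\ge8/\ve$. Finally $\min(1,|d|/\rho)\ge|d|/|x|$.
\end{proof}

\section{The barrier and its distribution}\label{barrier}

\begin{proof}[Proof of Proposition \ref{pbar}]
Let $|d(x)|<4M\rho(x)$, and let $p$ be a point of $\pp E$ nearest to $x$. Along the segment from $x$ to $p$ we have $|\rho-\rho(x)|\le4\delta\rho(x)$. Hence $p\in\Sigma$ and $|d(x)|<\rho(p)/(2\ve)$. The tangent balls show that $p$ is unique and that $x$ is not a focal point, so $d$ is smooth near $x$.

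The nonzero eigenvalues of $D^2d(x)$ are $-k_i/(1-dk_i)$, where the $k_i$ are the principal curvatures at $p$. Therefore
$$
|D^2d|\le2|A_\Sigma|\le C\ve/\rho,\qquad|\Delta d|\le|H_\Sigma|+2|d||A_\Sigma|^2\le C\ve/\rho .
$$
Along the segment, $\nu(p)\cdot\nabla w$ changes by at most $CM\ve/\rho$. This proves \eqref{d}.

With $\tau=d/(M\rho)$ we have
\begin{align*}
\nabla f&=\psi'\nabla d+M(\psi-\tau\psi')\nabla\rho,\\
D^2f&=\psi'D^2d+M(\psi-\tau\psi')D^2\rho+\frac{\psi''}{M\rho}(\nabla d-\tau M\nabla\rho)^{\otimes2}.
\end{align*}
Where $|\tau|>3$, $f$ is locally a constant multiple of $\rho$. This gives smoothness and \eqref{f}, and the bound for $D^2T$ follows.

Finally, $\nabla T=e^w(\nabla f+f\nabla w)$. If $|f|\le4K\rho$, then $f=d$ and $|\nabla f+f\nabla w|^2\ge1-C\delta$ by \eqref{d}. Otherwise $|\nabla f+f\nabla w|\ge|f|/(K\rho)-2\ge|f|/(2K\rho)$.
\end{proof}

The hypotheses are invariant under dilations and under adding a constant to $w$. When estimating at a point $x\in\Omega$ we may and shall assume that
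\begin{equation}\label{norm}
\rho(x)=1,\qquad w(x)=0 .
\end{equation}
We write $X=x+rZ$, and $\|\cdot\|_q$ denotes the $L^q$ norm of a random variable. The point $X$ has the law of a Brownian motion started at $x$, at time $r^2$.

The function $1/\rho$ is positive and superharmonic in $\Omega$, and tends to infinity on $S$. Hence this Brownian motion never hits $S$, and
\begin{equation}\label{rho}
\EE\,\rho(X)^{-1}\le1 .
\end{equation}
The same bound holds at stopping times. In particular $S$ is null and $\rho^{-1}$ is locally integrable. For $a\in\{2,4\}$ and $|j|\le4$, \eqref{W1} and \eqref{W2} give
$$
\Delta(e^{-aw}\rho^j)=e^{-aw}\rho^{j-2}\big(-a+a^2\rho^2|\nabla w|^2+O(\ve)\big)\le-e^{-aw}\rho^{j-2}.
$$
By It\^o's formula and Fatou's lemma,
\begin{equation}\label{mom}
\EE\,(e^{-aw}\rho^j)(X)\le1,\qquad\int_0^\infty\EE\,(e^{-2w}\rho^{-2})(X)\,r\,dr\le1 .
\end{equation}
Define $Q(r)=r^{-1}+\|(e^{-w}/\rho)(X)\|_2$. The Cauchy--Schwarz inequality yields
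\begin{equation}\label{Q}
\int_R^\infty Q(r)\frac{dr}r\le\frac2R\quad\text{for all }R>0,\qquad \EE\,e^{-2w(X)}\le Q(r).
\end{equation}

\begin{lemma}\label{dens}
For all $\lambda,r>0$,
\begin{equation}\label{dens1}
\PP(0<T(X)\le\lambda)\le C\lambda Q(r).
\end{equation}
If $g:\R^N\to[0,1]$ is Lipschitz, then
\begin{equation}\label{dens2}
\EE\big[g(X);\,0<T(X)\le\lambda\big]\le C\lambda\Big(1+\frac1r+\operatorname{Lip}g\Big)\PP(g(X)>0)^{1/4}.
\end{equation}
\end{lemma}

\begin{proof}
We use the standard Gaussian integration by parts, see \cite{nualart}. For a compactly supported Lipschitz vector field $V$ put $D^*V=V(X)\cdot Z/r-\operatorname{div}V(X)$. Then
$$
\EE[(\nabla u\cdot V)(X)]=\EE[u(X)D^*V],\qquad\|D^*V\|_2\le\frac1r\|V(X)\|_2+\|DV(X)\|_2 .
$$
Let $v=\nabla T/|\nabla T|^2$. By \eqref{T}, $|v|+\rho|Dv|\le Ce^{-w}$. We take $u=\min(T_+,\lambda)$ and $V=\zeta_tgv$. Here $\zeta_t$ is a cutoff with compact support in $\Omega$, which tends to $1$ as $t\to0$ and satisfies $|\nabla\zeta_t|\le C\rho^{-1}\chi_{\{\rho<t\}}+Ct$. By \eqref{mom}, $|v||\nabla\zeta_t|\to0$ in $L^2$. In the limit,
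$$
\EE[g;\,0<T\le\lambda]\le C\lambda\Big(\frac1r\|ge^{-w}\|_2+\big\|(g/\rho+|\nabla g|)e^{-w}\big\|_2\Big),
$$
with all functions evaluated at $X$. The choice $g=1$ gives \eqref{dens1}. H\"older's inequality and \eqref{mom} with $a=4$ give \eqref{dens2}.
\end{proof}

\section{Limit problem}\label{limit}

We show that, for bounded $r$, the pair $(f(X),w(X))$ is nearly Gaussian. We first localize, keeping the normalization \eqref{norm}. Let $\tilde\rho$ be a smooth nondecreasing function of $\rho$, equal to $\rho$ for $\rho\in[\frac12,2]$ and constant for $\rho\le\frac14$ and for $\rho\ge4$. Let $0\le\chi\le1$ be a smooth function of $\rho$, equal to $1$ on $[\frac12,2]$ and supported in $[\frac14,4]$. Set
$$
\tilde f=\chi f,\qquad\tilde w=\chi M\psi(w/M).
$$
These functions are smooth on $\R^N$, with gradients bounded by $C$. We have $\tilde f=f$ and $\tilde w=w$ on the set
$$
U=\{\tfrac12<\tilde\rho<2,\ |\tilde w|<M\}.
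$$
By \eqref{W1}, \eqref{W2} and \eqref{f}, on all of $\R^N$,
\begin{equation}\label{tilde}
\begin{gathered}
|\nabla\tilde\rho|+|D^2\tilde\rho|+|\Delta\tilde\rho|+|D^2\tilde f|+|\Delta\tilde f|+|D^2\tilde w|\le C\delta,\\
|\Delta\tilde w|\le C .
\end{gathered}
\end{equation}

\begin{lemma}\label{loc}
Let $0<r\le R$ and $2\le q<\infty$. Let $Y$ be either $Z$ or its orthogonal projection on a fixed linear hyperplane, and let $z=x+rY$. With constants depending on $K,R,q$,
\begin{gather*}
\|\tilde\rho(z)-1\|_q+\|\nabla\tilde f(z)-\nabla f(x)\|_q+\|\nabla\tilde w(z)-\nabla w(x)\|_q\le C\delta r,\\
\|\tilde f(z)-f(x)-r\nabla f(x)\cdot Y\|_q+\|\tilde w(z)-r\nabla w(x)\cdot Y-\tfrac12r^2\|_q\le C\delta r^2 .
\end{gather*}
Moreover $\PP(X\notin U)\le C\delta^2r^2$ and $\|\Delta\tilde w(X)-1\|_2\le C\delta$.
\end{lemma}

\begin{proof}
For $\tilde\rho$ and $\tilde f$, apply Lemma \ref{A} with $b=0$ and $\alpha=C\delta$. The same lemma with $b=0$ and $\alpha=C$ gives $\|\tilde w(X)\|_2\le Cr$. Chebyshev's inequality then bounds $\PP(X\notin U)$. On $U$ we have $\Delta\tilde w=\tilde\rho^{-2}$, whence $\|\Delta\tilde w(X)-1\|_2\le C\delta$. We can now apply Lemma \ref{A} to $\tilde w$ with $b=1$ and $\alpha=C\delta$.
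\end{proof}

At a point $p\in\Sigma$ we may apply \eqref{A3} to $\tilde f$. This gives
\begin{equation}\label{half}
\Big|\PP(p+rZ\in E)-\frac12\Big|\le C(K,R)\,\delta\,\frac r{\rho(p)}\qquad\text{for }r\le R\rho(p).
\end{equation}

Let $\Phi$ be the standard normal distribution function, and let $\Psi=\Phi-\frac12$. The function $\Psi$ is odd. On $[0,\infty)$ it is concave and $\Psi(\tau)\ge\frac13\min(\tau,1)$. If $d(x)=c$, the formal limit of $\PP(X\in F_x)-\frac12$ as $\ve\to0$ is
$$
m(c,k,r)=\EE\,\Psi\Big(\frac{c(1-e^{-\omega})}r\Big),
$$
where $\omega$ is Gaussian with mean $r^2/2$ and standard deviation $kr$, and $k=|\nabla w(x)|$.

\begin{lemma}\label{model}
Let $c>0$ and $\frac1{2K}\le k\le\frac14$. Then $m(c,k,r)\ge0$ for all $r>0$, and $m(c,k,r)\ge\kappa\min(c,1)\,r$ for $r\le1$.
\end{lemma}

\begin{proof}
For $\tau>0$, the density of $\omega$ at $-\tau$ is $e^{-\tau/k^2}\le e^{-2\tau}$ times its density at $\tau$. By concavity, $\Psi(c(e^\tau-1)/r)\le e^\tau\Psi(c(1-e^{-\tau})/r)$. Pairing $\tau$ with $-\tau$, we obtain
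$$
m\ge\EE\Big[(1-e^{-\omega})\Psi\Big(\frac{c(1-e^{-\omega})}r\Big);\ \omega>0\Big]\ge0 .
$$
The event $\omega\ge kr$ has probability at least $\Phi(-1)$. On it, $1-e^{-\omega}\ge kr/2$ if $r\le1$.
\end{proof}

\section{The curvature near the surface}\label{near}

In this section $c=d(x)\in(0,R_1]$, so that $T(x)=c$. We write $e=\nabla d(x)$, and $p=x-ce$ is the nearest point of $\Sigma$. The gain in Lemma \ref{model} vanishes with $c$ and with $r$, so we need an error which is small relative to their product. To achieve this we subtract the probability that appears in the equation at $p$.

\begin{lemma}\label{short}
Let $R\ge1$ and $\eta>0$. If $\ve$ is small in terms of $K,R_1,R,\eta$, there are $c'\in[\frac c2,2c]$ and $k\in[\frac1{2K},\frac14]$ such that
$$
\PP(x+rZ\in F_x)-\PP(p+rZ\in E)\ge m(c',k,r)-\eta cr\qquad\text{for }0<r\le R .
$$
\end{lemma}

\begin{proof}
Here $C$ may depend on $K,R_1,R$. Write $Z=Z'+\xi e$ with $Z'\perp e$, and put
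$$
z=x+rZ',\qquad\omega=r\nabla w(x)\cdot Z'+\tfrac12r^2 .
$$
By \eqref{d}, $|\pp_ew(x)|\le C\delta$. So the length $k$ of the projection of $\nabla w(x)$ on $e^\perp$ lies in $[\frac1{2K},\frac14]$, and $c'=c/(1+c\,\pp_ew(x))$ lies in $[\frac c2,2c]$.

The points $x+rZ$ and $p+rZ$ lie on the line $\sigma\mapsto z+\sigma e$. If $\varphi_r$ is the density of $r\xi$, the quantity to be estimated equals
\begin{equation}\label{split}
\EE J-\PP(0<T(X)\le c),\qquad J=\int\chi_E(z+\sigma e)\big(\varphi_r(\sigma)-\varphi_r(\sigma+c)\big)d\sigma .
\end{equation}
Define
\begin{align*}
V&=|\tilde f(z)-c|+|\tilde w(z)|+\frac{|\tilde\rho(z)-1|+|\nabla\tilde f(z)-e|+|\nabla\tilde w(z)-\nabla w(x)|}\delta,\\
W&=e^{|\omega|}+\frac{|\omega|+V}r+\frac{|\tilde f(z)-c|+|\tilde w(z)-\omega|}{\delta r^2}.
\end{align*}
By \eqref{tilde}, $V$ is a $C$-Lipschitz function of $z$. By Lemma \ref{loc}, $\|W\|_q\le C_q$ for every $q$, and so $\|V\|_q\le C_qr$. Let $B\ge2$ be a constant to be chosen. We call the line {\em good} if $V\le B$.

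\medskip\noindent{\bf Step 1. The exceptional part.}
The function $g=\min(1,(V+|\sigma|-B+1)_+)$ is a $C$-Lipschitz function of $X=z+\sigma e$, and $\PP(g>0)\le C(r/B)^{12}$. By \eqref{dens2},
$$
\PP\big(0<T(X)\le c,\ \max(V,|r\xi|)>B\big)\le Ccr/B .
$$
We also have $|J|\le c/r$ and $|\Psi(c'(1-e^{-\omega})/r)|\le CcW^2$. Hence the lines that are not good contribute at most $Ccr/B$, in absolute value, to $\EE J$ and to $m(c',k,r)$.

\medskip\noindent{\bf Step 2. A good line.}
Let $B'=4(R_1+B)e^{B+1}$, and consider the segment $|\sigma|\le B'$ of a good line. If $\ve$ is small in terms of $B$, the segment lies in $U$, and on it
$$
f=d,\qquad|\pp_ew|\le C_B\delta,\qquad|w|\le B+1 .
$$
Since $D^2d\,\nabla d=0$, we have $|\pp_\sigma\nabla d|=|D^2d\,(e-\nabla d)|\le C\ve|\nabla d-e|$. By Gronwall's inequality, on the whole segment,
\begin{equation}\label{slope}
0\le1-\pp_ed=\tfrac12|\nabla d-e|^2\le2\delta^2V^2\le\min(\tfrac12,\,2\delta^2r^2W^2).
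\end{equation}

So $d$ is increasing along the segment, and vanishes at one point $\sigma_0$, with $|\sigma_0|\le2(R_1+B)$. Also $T>c$ at $\sigma=B'$. Let $\sigma_1$ be the last point of the segment at which $T=c$, and put
$$
\zeta=\sigma_0+c,\qquad a=\sigma_1-\zeta .
$$
In the integral $J$ we may replace $\chi_E$ by the characteristic function of $\{\sigma>\sigma_0\}$, with an error at most $2c\varphi_r(B)\le Ccr/B$. The part of $\{0<T\le c\}$ in the segment is contained in $(\sigma_0,\sigma_1]$, and the part outside it was estimated in Step 1. Apart from these errors, the contribution of the line to \eqref{split} is at least
\begin{equation}\label{line}
\Phi\Big(-\frac{\zeta+a}r\Big)-\Phi\Big(-\frac\zeta r\Big)\ge\Psi\Big(-\frac ar\Big)-\frac{|a||\zeta|}{r^2}.
\end{equation}

\medskip\noindent{\bf Step 3. Expansion of $a$ and $\zeta$.}
In this step $O(t)$ denotes a quantity bounded by $C_B\,t$ times a fixed power of $W$. From $d(z)=c+O(\delta r^2)$ and \eqref{slope} we get $\zeta=O(\delta r^2)$. Let $w_1=w(z+\sigma_1e)$. Since $\sigma_1-\sigma_0=c+a$, the equation $T=c$ and \eqref{slope} give
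\begin{equation}\label{a}
a=c(e^{-w_1}-1)+O(c\delta^2r^2).
\end{equation}
Now $|w_1|\le B+1$ and $|w_1|\le|w(z)|+C_B\delta(|a|+|\zeta|)$. We insert this in \eqref{a} and absorb the term containing $|a|$. It follows that $a=O(cr)$, $\sigma_1=O(r)$ and $w_1=O(r)$.

Between $z$ and $z+\sigma_1e$ we therefore have $\pp_ew=\pp_ew(x)+O(\delta r)$. Thus
$$
w_1=\omega+a\,\pp_ew(x)+O(\delta r^2),\qquad e^{-w_1}=e^{-\omega}-a\,\pp_ew(x)+O(\delta r^2).
$$
By \eqref{a}, $a=c'(e^{-\omega}-1)+O(c\delta r^2)$. The right side of \eqref{line} is then
$$
\Psi\Big(\frac{c'(1-e^{-\omega})}r\Big)+O(c\delta r).
$$
Taking expectations, we find that \eqref{split} is at least $m(c',k,r)-(C/B+C_B\delta)cr$. We choose $B$ large and then $\ve$ small.
\end{proof}

\begin{proof}[Proof of Proposition \ref{pnear}]
The laws of $x+rZ$ and $p+rZ$ differ by at most $c/r$ in total variation. By \eqref{dens1}, for all $r$,
$$
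\PP(x+rZ\in F_x)-\PP(p+rZ\in E)\ge-CcQ(r),
$$
where $C$ depends only on $K$. We use this for $r>R$, and Lemmas \ref{short} and \ref{model} for $r\le R$. Since $\HH_E(p)=0$, formulas \eqref{gauss} and \eqref{Q} give
$$
\HH_{F_x}(x)\ge\frac{\kappa\min(c,1)-\eta cR}{1-s}-\frac{Cc}R .
$$
Recall that $c\le R_1\min(c,1)$. It suffices to choose $R$ with $CR_1/R\le\kappa/4$, and then $\eta$ with $\eta RR_1\le\kappa/4$.
\end{proof}

\section{The curvature away from the surface}\label{far}

For small $s$, the large values of $r$ can contribute a term of order $1/s$ to \eqref{gauss}. Only the equation controls this term, and we must carry that information from $\Sigma$ to distant points. Let
$$
\pi(x)=\int_0^\infty\PP(x+rZ\notin E)\frac{dr}{r^{1+s}} .
$$

\begin{lemma}\label{tail}
Let $R_1\ge1$, and let $\ve$ be small in terms of $K$ and $R_1$. If $x\in\Omega$ and $d(x)\ge R_1\rho(x)$, then
$$
\rho(x)^s\pi(x)\le\frac{R_1^{-s}}{2s}+3R_1^{-s}+\frac{C(K,R_1)\,\delta}{1-s}.
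$$
\end{lemma}

\begin{proof}
Assume \eqref{norm}. Suppose first that $d(x)=R_1$, and let $p$ be the nearest point of $\Sigma$. For $r\le R_1$, Lemma \ref{loc} gives $\|\tilde f(X)-R_1\|_2^2\le2r^2$. Hence $\PP(X\notin E)\le2r^2/R_1^2$. For $r>R_1$ we use $\PP(X\notin E)\le\PP(p+rZ\notin E)+R_1/r$. The equation at $p$ and \eqref{half} give
$$
\int_{R_1}^\infty\Big(\PP(p+rZ\notin E)-\frac12\Big)\frac{dr}{r^{1+s}}=\int_0^{R_1}\Big(\PP(p+rZ\in E)-\frac12\Big)\frac{dr}{r^{1+s}}\le\frac{C(K,R_1)\delta}{1-s}.
$$
Adding these estimates proves the claim in this case.

In general, let $\beta_t$ be a Brownian motion started at $x$, so that
$$
\pi(x)=\frac12\int_0^\infty\PP(\beta_t\notin E)\,t^{-1-s/2}dt .
$$
Let $\tau$ be the first time at which $d(\beta_t)=R_1\rho(\beta_t)$. The path stays in $E$ up to time $\tau$, and $t^{-1-s/2}$ is decreasing. By the strong Markov property, $\pi(x)\le\EE[\pi(\beta_\tau);\tau<\infty]$. By \eqref{rho} at the time $\tau$ and Jensen's inequality, $\EE[\rho(\beta_\tau)^{-s};\tau<\infty]\le1$. The first case now gives the result.
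\end{proof}

\begin{proof}[Proof of Proposition \ref{pfar}]
We shall choose $R_2\ge1$, then $R_1\ge\max(R_2,8K)$, and then $\ve$. Assume \eqref{norm}, and let $c=f(x)\in(R_1,3M]$.

\medskip\noindent{\bf The range $r\le R_2$.}
Let $\ell$ be a smooth function on $\R$, equal to $\log$ on $[\frac12,2]$ and locally constant outside $[\frac14,4]$. Put $u=\tilde w+\ell(\tilde f/c)$. Then $u(x)=0$ and $\frac1{2K}\le|\nabla u(x)|\le\frac12$. By \eqref{tilde} and Lemma \ref{loc}, Lemma \ref{A} applies to $u$ with $b=1$ and $\alpha=C(K,R_2)(\delta+R_1^{-2})$.

On $U\cap\{|\tilde f-c|<c/2\}$ we have $u=\log(T/c)$. The probability that $X$ is outside this set is at most $C(K,R_2)(\delta+R_1^{-1})r$. By \eqref{A3},
\begin{equation}\label{far1}
\PP(X\in F_x)-\frac12\ge\Psi(r)-C(K,R_2)(\delta+R_1^{-1})r\ge\frac14\min(r,1),
\end{equation}
provided $R_1$ is large and $\ve$ is small in terms of $R_2$.

\medskip\noindent{\bf The range $r>R_2$.}
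It\^o's formula, \eqref{f} and \eqref{rho} give $\EE|f(X)-c|\le2r+C\delta r^2$. This is at most $Cr$ when $r\le c$. For such $r$, by \eqref{Q},
$$
\PP(0<T(X)\le c)\le\PP(f(X)\le c/2)+\PP(e^{w(X)}\le2)\le Cr/c+4Q(r).
$$
For $r>c$ the same probability is at most $CcQ(r)$, by \eqref{dens1}. Using \eqref{Q} again, we obtain
\begin{equation}\label{far2}
\int_{R_2}^\infty\PP(0<T(X)\le c)\frac{dr}{r^{1+s}}\le C_0R_2^{-s},
\end{equation}
where $C_0$ depends only on $K$.

\medskip
We have $\PP(X\in F_x)=1-\PP(X\notin E)-\PP(0<T(X)\le c)$. Combining \eqref{far1}, \eqref{far2} and Lemma \ref{tail}, and using $R_1\ge R_2$, we get
\begin{align*}
\HH_{F_x}(x)&\ge\frac1{4(1-s)}+\frac14R_2^{-s}\log R_2+\frac{R_2^{-s}}{2s}-\pi(x)-C_0R_2^{-s}\\
&\ge\frac{\frac14-C(K,R_1)\delta}{1-s}+R_2^{-s}\Big(\frac14\log R_2-C_0-3\Big).
\end{align*}
We take $\log R_2=4(C_0+3)$, then $R_1$ as required for \eqref{far1}, and finally $\ve$ small.
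\end{proof}

\section{Existence and minimality of isoparametric $s$-cones}\label{iso}

We recall the structure of an isoparametric family with $g\ge2$, see \cite{munzner}. There are two focal submanifolds, of codimensions $m_1+1\ge2$ and $m_2+1\ge2$ in $S^{N-1}$, and $N-2=g(m_1+m_2)/2$. If $\theta$ is the distance to the first, then $\pi/g-\theta$ is the distance to the second. The leaves are the sets $\Gamma_a=\{\theta=a\}$, $0<a<\pi/g$, and
$$
\Delta\theta=b(\theta):=\frac g2\Big(m_1\cot\frac{g\theta}2-m_2\tan\frac{g\theta}2\Big).
$$
On $\Gamma_a$ we have $|H|=|b(a)|$ and, by the Riccati equation,
\begin{equation}\label{ric}
|A|^2+N-2=-b'(a)=\frac{g^2}4\Big(\frac{m_1}{\sin^2(ga/2)}+\frac{m_2}{\cos^2(ga/2)}\Big).
\end{equation}
The zero $a_*$ of $b$ satisfies $\sin^2(ga_*/2)=m_1/(m_1+m_2)$ and $-b'(a_*)=g(N-2)$.

\begin{proof}[Proof of Theorem \ref{teo2}]
Let $E_a$ be the cone over $\{\theta<a\}$, and let $x\in\Gamma_a$. The angular part of a Brownian motion in $\R^N$ is a spherical Brownian motion run with an independent clock. The latter does not hit the focal submanifolds. Along it $\theta$ solves
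$$
d\theta_t=\sqrt2\,dB_t+b(\theta_t)\,dt,\qquad\theta_0=a,
$$
where $B_t$ is a real Brownian motion. Thus $\PP(x+rZ\in E_a)$ is an average over $t$ of $\PP(\theta_t<a)$. In particular $h(a)=\HH_{E_a}(x)$ does not depend on $x\in\Gamma_a$. It is continuous in $a$, since the leaves vary smoothly.

\medskip\noindent{\bf Uniqueness.}
We use a rotation, as is done in \cite{ddw} for Lawson cones. Let $a<a'$, and rotate by the angle $a'-a$ in the plane spanned by $x$ and $\nabla\theta(x)$. This takes $x$ to a point of $\Gamma_{a'}$. It moves no point of the sphere by more than $a'-a$, so it maps $E_a$ into $E_{a'}$. The part of $E_{a'}$ which is not covered has positive measure. Hence $h(a)<h(a')$.

\medskip\noindent{\bf Existence and location.}
Let $\lambda=\sqrt{2/(N-2)}$. We claim that $\PP(\theta_t<a)\le\frac12$ for all $t$, and hence $h(a)\le0$, in each of the two cases
$$
a=a_*/2,\qquad a=a_*-2\lambda>0 .
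$$

In the first case $b\ge0$ on $(0,2a]$. Let $y_t$ be the process $a+\sqrt2B_t$ reflected at $0$ and at $2a$. The difference $y_t-\theta_t$ cannot increase while it is positive, so $\theta_t\ge y_t$. The law of $y_t$ is symmetric about $a$, and the claim follows.

In the second case $b\ge b_0:=(N-2)\lambda$ on $(0,a+\lambda]$, by \eqref{ric}. In the same way $\theta_t\ge y_t$, where now $y_t$ is $a+\sqrt2B_t+b_0t$ reflected downwards at $a+\lambda$. We have $b_0\lambda=2$. With $v=b_0\sqrt{t/2}$, the distribution of reflected Brownian motion with drift gives
$$
\PP(y_t<a)=\frac12-\Psi(v)+e^{-2}\Phi\Big(v-\frac2v\Big).
$$
Since $\Phi(v-2/v)\le\min(v,1)$ and $e^{-2}<\frac13$, this is at most $\frac12$.

Exchanging the two focal submanifolds gives the opposite inequalities on the other side of $a_*$. Therefore $h$ has a unique zero $a_s$, and
\begin{equation}\label{where}
\frac{a_*}2\le a_s\le\frac12\Big(a_*+\frac\pi g\Big),\qquad|a_s-a_*|\le2\lambda .
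\end{equation}

\medskip\noindent{\bf Minimality.}
On the first interval in \eqref{where}, the sine and the cosine in \eqref{ric} are at least half their values at $a_*$. Thus $-b'\le4g(N-2)\le24N$ there. On $\Gamma_{a_s}$ we get $|A|^2\le24N$ and $|H|\le48N\lambda$.

The normal geodesic through a point of $\Gamma_{a_s}$ meets the focal submanifolds at distances $a_s$ and $\pi/g-a_s$. The balls with these centers and radii lie on the two sides of $\Gamma_{a_s}$. So the normal radius is at least
$$
\min\Big(a_s,\frac\pi g-a_s\Big)\ge\frac1{g\sqrt{m_1+m_2}}\ge\frac1{6\sqrt N}.
$$
Hence \eqref{crit} holds as soon as $\sqrt N$ exceeds an absolute multiple of $L$.
\end{proof}

\section{Stratified minimizing cones}\label{strat}

\subsection{The construction}

Let $D\ge4$, and let $n$ be a multiple of $2^D$. Tensor products of $2\times2$ matrices provide symmetric $n\times n$ matrices $P_1,\dots,P_{D+1}$ with $P_aP_b+P_bP_a=2\delta_{ab}I$. Define
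$$
\Pi:\R^n\to\R^D,\qquad\Pi(x)=(P_1x\cdot x,\dots,P_Dx\cdot x).
$$
Then
\begin{equation}\label{Pi}
\Delta\Pi=0,\qquad D\Pi\,D\Pi^T=4|x|^2I,\qquad|\Pi(x)|\le|x|^2 .
\end{equation}
If $v\in\R^D$ is a unit vector and $x$ is fixed by the reflection $\sum v_aP_a$, then $\Pi(x)=|x|^2v$. Together with \eqref{Pi}, this shows that $\Pi$ is open and onto. The eigenvectors of $P_{D+1}$ are nonzero points of $\Pi^{-1}(0)$.

Fix $k\ge1$. In this section constants may depend on $k$. Take a large even number $N_k$, and then $N_{k-1},\dots,N_0=N$, so that $N_{j-1}$ is a multiple of $2^{N_j}$ and the numbers $n_j=N_j-2$ satisfy $n_{j-1}\ge k^2n_j$. Let $\Pi_j:\R^{N_{j-1}}\to\R^{N_j}$ be maps as above, and put
$$
Y_0(x)=x,\qquad Y_j=\Pi_j\circ Y_{j-1},\qquad S_j=\{Y_j=0\}.
$$
Write $Y_k=(Y^+,Y^-)\in\R^{N_k/2}\times\R^{N_k/2}$, and define
$$
P=|Y^+|^2-|Y^-|^2,\qquad E=\{P>0\},\qquad S=S_k .
$$
Let $\Lambda_j=2^j|Y_0|\cdots|Y_{j-1}|$, with $\Lambda_0=1$. By \eqref{Pi}, for functions $u,v$ on $\R^{N_j}$,
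\begin{equation}\label{morph}
\nabla(u\circ Y_j)\cdot\nabla(v\circ Y_j)=\Lambda_j^2\,(\nabla u\cdot\nabla v)\circ Y_j,\qquad\Delta(u\circ Y_j)=\Lambda_j^2\,(\Delta u)\circ Y_j .
\end{equation}

\subsection{Proof of Theorem \ref{teo3}}

\noindent{\bf The equation.}
Let $\Theta=(|Y_0|^2,\dots,|Y_{k-1}|^2,Y_k)$. By \eqref{morph} and Euler's identity,
$$
\Delta|Y_j|^2=2N_j\Lambda_j^2,\qquad\Delta Y_k=0,\qquad DY_k\,DY_k^T=\Lambda_k^2I,
$$
$$
DY_j\,\nabla|Y_i|^2=2^{j-i+1}\Lambda_i^2Y_j\quad(i\le j).
$$
Hence there is a differential operator $\mathcal L$ with polynomial coefficients such that $\Delta(u\circ\Theta)=(\mathcal Lu)\circ\Theta$. It commutes with the action of $O(N_k)$ on the last group of variables.

The mean of a polynomial over a sphere $\pp B(x,r)$ is a universal combination of its iterated Laplacians at $x$, by Pizzetti's formula. So the image under $Y_k$ of the surface measure of $\pp B(x,r)$ has moments which are invariant under the stabilizer of $Y_k(x)$ in $O(N_k)$. This measure has compact support, and is therefore itself invariant.

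If $P(x)=0$, choose an orthogonal matrix $\mathcal R$ with $\mathcal RY^+(x)=Y^-(x)$. The map $(u,v)\mapsto(\mathcal R^{-1}v,\mathcal Ru)$ fixes $Y_k(x)$ and changes the sign of $|u|^2-|v|^2$. Thus every sphere centered at $x$ meets $\{P>0\}$ and $\{P<0\}$ in sets of equal measure, and $H^s_E(x)=0$ for all $s$.

\medskip\noindent{\bf The weight.}
In $\Omega=\R^N\setminus S$ put $\ell_j=\log|Y_j|$ and $g_j=\Lambda_j/|Y_j|$. Then
$$
|\nabla\ell_j|=g_j,\qquad\Delta\ell_j=n_jg_j^2,\qquad\nabla\ell_i\cdot\nabla\ell_j\ge0,\qquad g_{j+1}\ge2g_j .
$$
For a map $\Pi$ on $\R^n$ the chain rule gives $|D^2(u\circ\Pi)|\le4|x|^2|D^2u|+2\sqrt n\,|\nabla u|$. Iterating this, we get
\begin{equation}\label{hess}
|D^2\ell_j|\le g_j\sum_{i\le j}\sqrt{N_i}\,g_i .
\end{equation}
With $\alpha=\frac1{16(k+1)}$ we define
$$
w=\alpha\sum_{j=0}^kn_j\ell_j,\qquad\text{so that}\qquad\rho^{-2}=\alpha\sum_{j=0}^kn_j^2g_j^2 .
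$$
Then $\alpha\le\rho^2|\nabla w|^2\le\frac1{16}$, and we take $K=\alpha^{-1/2}$. If $j$ is the first index for which $Y_j$ vanishes at a given point of $S$, then $g_j\to\infty$ at that point. So $\rho$ extends continuously by zero to $S$.

Since $\rho g_j\le C/N_j$, we have
$$
\rho|\nabla\ell_j|+\rho^2|\Delta\ell_j|\le C/N_j,\qquad\rho^2|D^2\ell_j|\le CN_k^{-1/2}/N_j .
$$
Hence $\rho^2|D^2w|\le CN_k^{-1/2}$. Moreover $\log g_j=j\log2+\sum_{i<j}\ell_i-\ell_j$. It follows that each $u=g_j^2$ satisfies
$$
\rho|\nabla u|+\rho^2|D^2u|+\rho^2|\Delta u|\le Cu/N_k .
$$
The same holds for their positive combination $u=\rho^{-2}$. Therefore $|\nabla\rho|+\rho|D^2\rho|+\rho|\Delta\rho|\le C/N_k$, and \eqref{W2} holds for large $N_k$.

Next, $|\nabla\log g_j|\le2g_j$. For $n_j\ge16$ this gives $\Delta g_j^2\le g_j^2\big(2\sum_{i<j}n_ig_i^2-n_jg_j^2\big)$. With $b_j=n_j^{3/2}g_j^2$ we find
$$
\frac1\alpha\Delta\rho^{-2}\le2\sum_{i<j}\Big(\frac{n_j}{n_i}\Big)^{1/2}b_ib_j-\sum_jb_j^2\le0 .
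$$
So $\rho^{-2}$ is superharmonic, and then so is $\rho^{-1}$. This completes \eqref{W1}.

\medskip\noindent{\bf The geometric hypotheses.}
The set $\Sigma$ is the zero set in $\Omega$ of $\phi=P/|Y_k|^2$. By \eqref{morph}, on $\Sigma$ we have $|\nabla\phi|=2g_k$ and $\Delta\phi=0$. Since $\phi$ is a function of $Y_j$ which is homogeneous of degree zero, $\nabla\phi\cdot\nabla\ell_j=0$ for every $j$. Thus $\pp_\nu w=0$. As in \eqref{hess},
$$
|D^2\phi|\le Cg_k\sum_i\sqrt{N_i}\,g_i\le CN_k^{-1/2}g_k/\rho\qquad\text{in }\Omega .
$$
Hence $|A_\Sigma|+|H_\Sigma|\le CN_k^{-1/2}/\rho$. On the ball of radius $\sqrt{N_k}\,\rho(p)$ about $p\in\Sigma$, the functions $\rho$ and $g_k$ vary by bounded factors. Taylor's formula for $\phi$ then gives tangent balls of radius $\sqrt{N_k}\,\rho(p)/C$ on both sides. For large $N_k$, Theorem \ref{teo4} shows that $E$ is $s$-minimizing for all $s$.

\medskip\noindent{\bf The singular set.}
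The maps $Y_j$ are open and onto, and $Y_j$ is a submersion outside $S_{j-1}$. So, for $j\ge1$, $S_j\setminus S_{j-1}$ is a nonempty smooth manifold which is dense in $S_j$. Near a point of $S_k\setminus S_{k-1}$, the set $\pp E$ is diffeomorphic to the product of a Simons cone and a Euclidean space. The singular set is closed, so it equals $S_k$.

Put $S_{-1}=\emptyset$. Near a point of $S_{j-1}\setminus S_{j-2}$, the set $S_j$ is diffeomorphic to the product of $\Pi_j^{-1}(0)$ and a Euclidean space. Write $D=N_j$ and $2l=N_{j-1}$, and split $x=(u,v)\in\R^l\times\R^l$ along the eigenspaces of $P_1$. The equation $\Pi_j(x)=0$ says that $|u|=|v|$, and that $v$ is orthogonal to the $D-1$ mutually orthogonal vectors $P_2u,\dots,P_Du$.

The link of $\Pi_j^{-1}(0)$ is thus an $S^{l-D}$-bundle over $S^{l-1}$. By the homotopy sequence and the Hurewicz theorem, its homology in degree $l-D$ is $\mathbb Z$, so it is not a homology sphere. The local homology of $S_j$ at these points is therefore not that of a manifold. The set of points near which $S_j$ is not a manifold is closed, and so it equals $S_{j-1}$. \qed

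\appendix

\section{Gaussian estimates}

We use the Gaussian Poincar\'e inequality $\|F-\EE F\|_q\le C_q\|\nabla F\|_q$ for real functions $F$ of $Z$. Here $C_2=1$, and $C_q$ does not depend on $N$; see \cite{pisier}.

\begin{lemma}\label{A}
Let $u\in C^\infty(\R^N)$, $x\in\R^N$, $b\in\R$ and $\alpha,r>0$. Assume that $|D^2u|\le\alpha$ everywhere, and that $\|\Delta u(x+tZ)-b\|_2\le\alpha$ for $0<t\le r$. Let $Y$ be $Z$ or its orthogonal projection on a linear hyperplane. Then, for $2\le q<\infty$,
\begin{gather}
\|\nabla u(x+rY)-\nabla u(x)\|_q\le C_q\alpha r,\label{A1}\\
\|u(x+rY)-u(x)-r\nabla u(x)\cdot Y-\tfrac12br^2\|_q\le C_q\alpha r^2 .\label{A2}
\end{gather}
If $k=|\nabla u(x)|>0$, then also
\begin{equation}\label{A3}
\Big|\PP\big(u(x+rZ)>u(x)\big)-\Phi\Big(\frac{br}{2k}\Big)\Big|\le\frac{C\alpha r}k .
\end{equation}
The constants do not depend on $N$.
\end{lemma}

\begin{proof}
We have $\EE u(x+rZ)-u(x)=\int_0^r\EE\Delta u(x+tZ)\,t\,dt$. The gradient of $\EE\Delta u(x+tZ)$ with respect to $x$ is $t^{-1}\EE[(\Delta u(x+tZ)-b)Z]$, whose length is at most $\alpha/t$. Hence
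$$
|\EE u(x+rZ)-u(x)-\tfrac12br^2|\le\alpha r^2,\qquad|\EE\nabla u(x+rZ)-\nabla u(x)|\le\alpha r .
$$

Let $F=|\nabla u(x+rZ)-\EE\nabla u(x+rZ)|$. Summing the Poincar\'e inequality over the components, we get $\|F\|_2\le\alpha r$. Since $F$ is $\alpha r$-Lipschitz in $Z$, also $\|F\|_q\le C_q\alpha r$. This proves \eqref{A1} for $Y=Z$. The remainder in \eqref{A2} has gradient $r(\nabla u(x+rZ)-\nabla u(x))$ with respect to $Z$, so \eqref{A2} follows for $Y=Z$.

Now let $Z=Y+\xi e$, where $e$ is a unit vector and $Y\perp e$. Replacing $Z$ by $Y$ changes $\nabla u$ by at most $\alpha r|\xi|$. It changes the remainder by at most $r|\xi||\nabla u(x+rZ)-\nabla u(x)|+\alpha r^2\xi^2$. This gives \eqref{A1} and \eqref{A2} in general.

For \eqref{A3} take $e=\nabla u(x)/k$. Taylor's formula in $\xi$ shows that
$$
|u(x+rZ)-u(x)-rk\xi-\tfrac12br^2|\le\alpha r^2W(1+\xi^2),
$$
where $W$ depends only on $Y$ and $\EE W\le C$. So the event in \eqref{A3} differs from $\{\xi>-br/(2k)\}$ only where
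$$
\Big|\xi+\frac{br}{2k}\Big|\le\frac{\alpha rW}k(1+\xi^2).
$$
Summing over unit intervals, we see that $\PP(|\xi-a|\le t(1+\xi^2))\le Ct$ for all $a\in\R$ and $t>0$. We apply this conditionally on $Y$.
\end{proof}

\end{document}
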